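# Oka quintic threefolds, and Oka Calabi–Yau hypersurfaces in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$, the Oka hypersurfaces of degree $n+2$ in $\mathbb P^{n+1}$ contain a nonempty Euclidean open set. In particular, an open set of smooth quintic threefolds are dominated by $\mathbb C^3$, contain dense entire curves, and have vanishing Kobayashi pseudodistance and pseudovolume.

## 1. Introduction

A complex manifold $X$ is *Oka* if every holomorphic map to $X$ from a neighbourhood of a compact convex set in any $\mathbb C^N$ is a uniform limit there of entire maps. For smooth hypersurfaces in $\mathbb P^{n+1}$, the following is known.

- In degree at most $n+1$ they are Oka, by An, Du, Guo, Wang and Xie [ADG1, Theorem 1.10].
- In degree at least $n+3$ they are not dominated by $\mathbb C^n$ [KO], so they are not Oka.
- In degree $n+2$ they are Oka for $n\le2$. Xie and Zhao [XZ] found the first Oka K3 surfaces, and OpenAI [O] proved that all K3 surfaces are Oka.

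The remaining case is degree $n+2$ with $n\ge3$, beginning with the quintic threefold. It is a basic test of Kobayashi's conjectures on the vanishing of the intrinsic pseudodistance and pseudovolume of Calabi–Yau manifolds [K]. To my knowledge, no smooth quintic threefold was known to be Oka or even dominable by $\mathbb C^3$. For general quintics, Campana and Winkelmann [CW] record only that the pseudodistance degenerates, because of rational curves.

Some Calabi–Yau threefolds fibred by tori are Oka [ADG2]. That method does not apply here. These hypersurfaces have Picard number one, and the very general one is not swept out by abelian varieties of dimension at least two [V].

Put $d=n+2$. For a form $F$ in $x_0,\dots,x_{n+1}$ and a set $J$ of indices, obtain $F_J$ by setting the variables outside $J$ to zero. Call $F$ *nondegenerate* if, for every nonempty $J$, the form $F_J$ has no critical point in $\mathbb C^J\setminus\{0\}$. General forms and the Fermat form are nondegenerate.

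**Theorem 1.** *Let $n\ge3$ and let $F_0$ be a nondegenerate form of degree $n+2$. For all $(t,F)$ sufficiently close to $(0,F_0)$ with $t\ne0$, the hypersurface*
$$X=\{x_0x_1\cdots x_{n+1}=tF(x)\}\subset\mathbb P^{n+1}$$
*is smooth and Oka.*

Standard properties of Oka manifolds [F, Chapter 5], together with [FL, Theorem 1.1], give the following.

**Corollary 2.** *For $n\ge3$, a nonempty open set of smooth hypersurfaces of degree $n+2$ in $\mathbb P^{n+1}$ are dominated by $\mathbb C^n$, are Gromov elliptic, contain dense entire curves, and have identically vanishing Kobayashi pseudodistance and Kobayashi–Eisenman pseudovolume. This set includes $\sum x_a^{n+2}=\psi\prod x_a$ for all large $|\psi|$.*

Thus a smooth Oka hypersurface of degree $e$ in $\mathbb P^{n+1}$ exists exactly when $e\le n+2$. I do not prove that *every* smooth hypersurface of degree $n+2$ is Oka.

**Method.** Our use of a toric degeneration was suggested by Chen's work on the six-sphere [Ch]; see also [DGKX]. He unwinds a toric degeneration into infinite rows, describes adjacent rows by explicit suspensions $uv=f$, and concludes by localization.

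Our $X$ is simply connected. We unwind the degeneration along an infinite path in its dual complex. Each crossing has a suspension model containing a family of cylinders. We sew these cylinders together while choosing the path adaptively, so that the sewing errors are corrected to a fixed finite order. At sparse times the path also contracts the transverse directions. This makes the remaining errors summable while keeping the total conformal length infinite.

Sewing annuli along a degeneration was used for K3 surfaces in [O], where there is one transverse dimension. The adaptive correction and the contraction are what handle higher dimensions. Our paths are modelled on Gross's broken lines [G], and the choice among finitely many corrections resembles blender arguments [BD].

## 2. A local criterion

Let $X$ be a compact complex $n$-manifold. Let $G\subset X$ be the open set of points $x$ with the following property. There are a neighbourhood $U$ of $x$, radii $R_\nu\to\infty$, and holomorphic maps
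$$h_{i,\nu}:U\times\{|\tau|<R_\nu\}\to X,\qquad h_{i,\nu}(y,0)=y\qquad(1\le i\le n),$$
converging locally uniformly on some fixed $U\times\{|\tau|<\tau_0\}$ to maps $h_i$, such that the vectors $\partial_\tau h_i(x,0)$ form a basis of $T_xX$.

**Theorem A** ([ADG1, Theorem 1.3]). *$X$ is Oka if and only if $G=X$.*

We shall prove that $G=X$. This equality gives the two vanishing statements of Corollary 2 directly, without Theorem A.

We use the standard gluing lemma for sprays, proved by Cauchy–Green splitting and a contraction; see [F, §5.9] or [ADG1, Lemmas 2.4–2.5].

> Let $U_1,U_2\subset\mathbb C$ be bounded open sets such that $U_1\setminus U_2$ and $U_2\setminus U_1$ have disjoint closures. Let $P$ be a polydisc whose coordinates include $n$ variables $y$. Let $H:U_1\times P\to X$ be holomorphic, with $\partial_yH$ and its inverse bounded over $U_1\cap U_2$. Suppose that holomorphic maps $H_\nu:U_2\times P\to X$ tend uniformly to $H$ over $U_1\cap U_2$. Shrink $P$ arbitrarily little. Then, for large $\nu$, the maps $H$ and $H_\nu$ agree over $U_1\cap U_2$ after holomorphic substitutions in $y$ that tend uniformly to the identity.

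The next lemma adapts arguments from [AF], [O, §2] and [ADG1, §3].

**Lemma 3.** *Let $A$ be a closed round annulus or disc, and let $f$ be a holomorphic map from a neighbourhood of $A$ to $X$. If $f(\partial A)\subset G$, then $f(A)\subset G$.*

*Proof.* Parameter polydiscs may shrink arbitrarily little, finitely many times.

*Local extension.* For $x\in G$ put $\Psi_0(y,\tau)=y$ and $\Psi_i=h_i(\Psi_{i-1},\tau_i)$. Restrict $y$ near $x$ and $\tau\in\mathbb C^n$ near $0$. Then all $\Psi_i$ stay in a compact subset of $U$, all $\partial_y\Psi_i$ are boundedly invertible, and $\Psi_n(x,\cdot)$ is biholomorphic onto a neighbourhood $W_x$ of $x$.

Let $S\subset\mathbb C$ be homeomorphic to $[0,1]^2$, with first coordinate $\chi$. Let $\varphi(z,v)$ be holomorphic for $z$ near $\{\chi\le a\}$ and $v$ in a polydisc, with values in $W_x$. We claim that, for $a'<a$, it is a uniform limit over $\{\chi<a'\}$ of holomorphic maps defined over the whole interior of $S$.

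Write $\varphi=\Psi_n(x,\tau(z,v))$. We prove the claim for $\Psi_i(y,\tau(z,v))$ by induction on $i$, with $y$ as an extra parameter. The case $i=0$ is trivial.

Choose $a'<a_1<a_2<a$, and let $H$ approximate the $(i-1)$-st map over $\{\chi<a_2\}$. By Oka–Weil, there are polynomials $\tau^\nu(z,v)$ tending to $\tau_i$ over $\{\chi\le a'\}$ and to $0$ over $\{a_1\le\chi\le a_2\}$. For large $\nu'\ge\nu$, the map $h_{i,\nu'}(H,\tau^\nu)$ is defined over $\{\chi<a_2\}$. Glue it to $H|_{\{\chi>a_1\}}$. The results tend to $h_i(H,\tau_i)$ over $\{\chi<a'\}$, which proves the claim.

*Enlarging $A$.* We treat an annulus centred at $0$; the disc is the same. Extend $f$ to a family $f(z,v)$, $v\in\mathbb C^n$ small, with $\partial_vf$ invertible [ADG1, Lemma 2.3]. Divide $\partial A$ into short arcs. Fix a polydisc $P$ such that each set $f(\text{arc}\times\overline P)$ lies in some $W_x$.

Given any larger annulus $A'$, join the endpoints of the arcs radially to $\partial A'$. By Mergelyan's theorem, approximate the radial retraction onto $A$, on the union of $A$ and these spokes, by a Laurent polynomial $g$. Then $f(g(z),v)$ is defined near that union.

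Each remaining sector has three sides on which this map takes values in one $W_x$. Apply the claim with these three sides as $\{\chi=0\}$, and glue. We obtain maps
$$H_\nu:\{1/\nu<|z|<\nu\}\times P'\to X$$
converging to $f$ on $A\times P'$, with $P'$ fixed.

For $z_0$ interior to $A$, the maps $H_\nu(z_0e^\tau,H_\nu(z_0,\cdot)^{-1}(y))$ form a family as in the definition of $G$. Its limiting velocity at $f(z_0)$ is $z_0f'(z_0)$. Applying this to the annuli $f(z,(z-z_0)u)$ for small $u\in\mathbb C^n$ gives spanning velocities. ∎

## 3. Broken lines and their holonomy

Rescale the coordinates and $t$ so that each $x_a^d$ has coefficient $1$ in $F_0$. Put $m=n-1$. Let $\Delta_i=\{v_i=0\}$ be the facets of the simplex $\{v\in\mathbb R^d:v\ge0,\ \sum v_a=1\}$. Set
$$E_i=\Big\{z\in\mathbb C^d:z_i=0,\ \sum z_a=0\Big\},\qquad E_{ij}=E_i\cap E_j\cong\mathbb C^m .$$

A *broken line* is a finite polygonal path with rational vertices. Each open segment lies in the relative interior of a facet and carries a rational velocity pointing along it. At a vertex $v$ the path passes from $\Delta_i$ to $\Delta_j$, $j\ne i$, and its velocity changes from $\mu$ to $\mu'$. With $J=\{a:v_a=0\}$ and $k=-\mu_j>0$, we require
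$$\mu'_a-\mu_a\le k\quad\text{for all }a,\qquad\text{with equality for }a\in J.\tag{1}$$
Thus $\mu_i'=k$, and $0<-\mu_a<k$ for $a\in J\setminus\{i,j\}$. The numbers $N_a=\mu_a-\mu_a'+k$ are nonnegative, vanish on $J$, and sum to $dk$.

### Crossing maps

At a given vertex, temporarily rescale time so that $\mu,\mu'\in(2d\mathbb Z)^d$. For $c\in E_{ij}$, the polynomial
$$f_c(w)=F_{0,J}\big((e^{-c_a}w^{-\mu_a})_{a\in J}\big)$$
is monic of degree $dk$ with constant term $1$. A *decoration* consists of a factorization
$$f_c(w)=\prod_{r=1}^{dk}(1+e^{\ell_r(c)}w),\qquad\sum_r\ell_r=0,$$
holomorphic on a convex open set of $c$'s, and a partition of the indices $r$ into sets $R_a$ of sizes $N_a$.

Put $h_a=\sum_{r\in R_a}\ell_r$, so that $h(c)\in E_{ij}$. The *crossing map* from an open subset of $E_i$ to $E_j$ is
$$c+\zeta\mu\longmapsto c-h(c)+\zeta\mu'.\tag{2}$$

If $J=\{i,j\}$, there is a *plain* decoration with $h=0$. Indeed, write $f_c=\prod_{\rho=1}^d(1+e^{\lambda_\rho}w^k)$ with $\sum\lambda_\rho=0$. Take the logarithms $(\lambda_\rho+\pi i s)/k$ with $s$ odd and $|s|<k$. For each $\rho$, assign $N_a/2d$ of the pairs $\pm s$ to $R_a$. Decorations are plain unless stated otherwise.

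Define volume forms on the $E_i$ by $dz_0\wedge\dots\wedge dz_{n+1}=dz_i\wedge d(\sum z_a)\wedge\mathrm{vol}_i$. The map (2) preserves them. This is because $\mu_i'=-\mu_j$, while $h$ depends only on the $J$-components of $c$ and has zero $J$-components.

### Loops

Fix a rational point $p$ interior to $\Delta_0$. Put $\alpha_*=p_1+p_2$ and $\alpha_a=p_a$ for $a\ge3$. Then $p$ lies on the segment from
$$A=(0,0,\alpha_*,\alpha_3,\dots)\quad\text{to}\quad B=(0,\alpha_*,0,\alpha_3,\dots),$$
which has direction $\mu_0=e_1-e_2$.

A *loop* is a decorated broken line from $p$ to $p$ with initial velocity $\mu_0$ and final velocity $\kappa\mu_0$, $\kappa>0$. We call $\kappa$ its *ratio*. Its crossing maps induce a *holonomy* $\phi$ on an open subset of
$$V=E_0/\mathbb C\mu_0\cong E_{01}=\Big\{(y_*,y_3,\dots,y_{n+1}):y_*+\sum y_a=0\Big\}.$$
Volume preservation gives
$$\det D\phi=1/\kappa.\tag{3}$$
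Loops can be concatenated after rescaling velocities. Holonomies then compose and ratios multiply.

**Lemma 4.** *Every element of $\mathrm{GL}^+(V_{\mathbb Q})$, and every translation by a vector of $2\pi iV_{\mathbb Q}$, is a holonomy.*

*Proof.* Fix $a\ge3$. Obtain $A',B'$ from $A,B$ by interchanging coordinates $0$ and $a$. The quadrilateral $ABB'A'$ runs through $\Delta_0,\Delta_2,\Delta_a,\Delta_1$ with velocities
$$e_1-e_2,\qquad e_0-e_a,\qquad e_2-e_1,\qquad e_a-e_0.$$
It satisfies (1), strictly outside $J$.

Its holonomy is the composite of the projections between consecutive spaces $E_{ij}$ along the segments. These projections just permute coordinates, and their composite is the identity. Use them to identify the four spaces with $V$.

Move $A'$ by a small $e\in V_{\mathbb Q}$, and determine successive speeds by $\mu_i'=k$. Condition (1) persists, and the holonomy becomes
$$\Big(I+e\otimes\frac{y_a}{\alpha_a}\Big)^{-1}\Big(I+e\otimes\frac{y_*}{\alpha_*}\Big)=I+\frac{e}{1+y_a(e)/\alpha_a}\otimes\vartheta_a,\qquad \vartheta_a=\frac{y_*}{\alpha_*}-\frac{y_a}{\alpha_a}.$$
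Hence $I+e'\otimes\vartheta_a$ is a holonomy for every small rational $e'$.

The $\vartheta_a$ form a basis of $V^*$, since a vector proportional to $\alpha$ has coordinate sum zero only if it vanishes. In the dual basis we have obtained all rational elementary and diagonal matrices near $I$. These generate $\mathrm{GL}_m^+(\mathbb Q)$ as a semigroup.

Finally, in the unperturbed quadrilateral, add $2\pi i$ and $-2\pi i$ to two logarithms in different sets $R_b$. This gives a nonzero translation in $2\pi iV_{\mathbb Q}$. Conjugation gives all the others. ∎

**Lemma 5.** *In suitable rational linear coordinates on $V$, both shears $y_2\mapsto y_2\pm\psi(y_1)$ are holonomies, for some function $\psi$ holomorphic near $0$. This function is not a polynomial, and $\operatorname{Re}\psi$ is nonconstant on the imaginary axis.*

*Proof.* Let $C=(\alpha_*,0,0,\alpha_3,\dots)$. The triangle $ABC$, with velocities $e_1-e_2$, $e_0-e_1$, $e_2-e_0$, satisfies (1) strictly outside $J$. So $A(\alpha)B(\alpha)C(\alpha)A(\alpha')B(\alpha')$ is a broken line for rational $\alpha'$ near $\alpha$, locally uniformly in $\alpha$. By compactness, we can travel between any two such base segments using plain vertices.

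Travel to a segment with $\alpha_3=\alpha_*/2$. There, follow the triangle $ABC'$, where
$$C'=(\alpha_*,0,0,0,\alpha_3+\alpha_4,\alpha_5,\dots),$$
and then travel back. The index $4$ exists because $n\ge3$. The velocities of this triangle are
$$e_1-e_2,\qquad e_0-e_1-\tfrac12(e_3-e_4),\qquad e_2-e_0+\tfrac12(e_3-e_4),$$
and they satisfy (1). At $C'$ we have $J=\{1,2,3\}$, $N_0,N_4>0$, and
$$f_c(w)=F_{0,J}(w^k,1,e^{-c_3}w^{k/2}).$$
The roots are algebraic in $e^{-c_3}$. We may therefore choose the $\ell_r$ holomorphic for $c_3$ in a disc $D$ centred at a point of $2\pi i\mathbb Q$.

The holonomy is $L_2S_RL_1$, where $S_R(c)=c-h(c_3)$ and $L_1,L_2$ are rational linear isomorphisms independent of the partition $R$. By (3) and Lemma 4, we may compose with $(L_2L_1)^{-1}$. Identifying $V$ with $E_{12}$ by $L_1$, we find that each $S_R$ is a holonomy.

The $S_R$ commute. Their product over all partitions is the identity, by symmetry and $\sum\ell_r=0$. So their inverses are holonomies too. Comparing partitions that differ by an exchange between $R_0$ and $R_4$ gives the holonomies
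$$c\mapsto c\pm\psi(c_3)(e_0-e_4),\qquad\psi=\ell_r-\ell_{r'},$$
for any $r\neq r'$.

Suppose that every such $\psi$ had constant real part on $D\cap i\mathbb R$. Then so would every $\ell_r$. The irreducible curve $f(x_1,x_3):=F_{0,J}(x_1,1,x_3)=0$ would meet a torus $|x_1|=r_1$, $|x_3|=r_3$ in infinitely many points. The irreducible Laurent polynomials $f$ and $\bar f(r_1^2/x_1,r_3^2/x_3)$ would then differ by a monomial factor. This is impossible, because their Newton polygons are a triangle and its negative.

Choose $\psi$ with nonconstant real part on $D\cap i\mathbb R$. If it were a polynomial, analytic continuation would make $e^{\psi(c_3)}$ a ratio of roots of $f_c$ for every $c_3$. For imaginary $c_3$, these ratios lie in a compact subset of $\mathbb C^*$. So $\operatorname{Re}\psi$ would be a bounded nonconstant polynomial on $i\mathbb R$, a contradiction.

Finally, move the centre of $D$ to $0$ by Lemma 4. ∎

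Call a $K$-jet $\xi$ at $0$ of a map $\mathbb C^m\to V\cong\mathbb C^m$ *unimodular* if $\det D\xi=1$ as a $(K-1)$-jet. The value $\xi(0)$ is arbitrary.

**Proposition 6.** *Let $\xi,\iota$ be unimodular $K$-jets and let $\lambda\in\{1,2\}$. There are loops of ratio $\lambda^m$, with holonomy $\phi$ defined near $\xi(0)$, for which the $K$-jet of $\phi(\xi(\lambda b))$ is arbitrarily close to $\iota$.*

*Proof.* By Lemma 4 and (3), $y\mapsto y/2$ is a holonomy of ratio $2^m$. So it suffices to treat $\lambda=1$.

Let $\Gamma$ be the semigroup of entire self-maps of $V$ that are, on each compact set, uniform limits of holonomies of ratio one. It is closed and contains $\mathrm{SL}_m(\mathbb R)$ and all imaginary translations.

Let $\mathcal P$ consist of the polynomials $P$ for which both shears $y_2\mapsto y_2\pm P(y_1)$ lie in $\Gamma$. Conjugation by positive rational diagonal matrices shows that $\mathcal P$ is a real vector space. Conjugation by imaginary translations shows that it is stable under $i\,d/dy$.

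Diagonal conjugates of the shears of Lemma 5 can be composed to give the shears by
$$\pm\epsilon^{-l}\sum_{j=0}^l(-1)^{l-j}\binom lj\psi((j+1)\epsilon y),\qquad\epsilon\in\mathbb Q_{>0}.$$
Letting $\epsilon\to0$ gives $\psi^{(l)}(0)y^l\in\mathcal P$, and hence $i^l\psi^{(l)}(0)\in\mathcal P$. By Lemma 5, one of these constants is not imaginary. Thus $\mathbb C\subset\mathcal P$, and $\Gamma$ contains all translations.

Consequently $\mathcal P$ is also stable under $d/dy$. Infinitely many $\psi^{(l)}(0)$ are nonzero, so $\mathcal P=\mathbb C[y]$. It follows that $\Gamma$ contains $\mathrm{SL}_m(\mathbb C)$ and every shear $y\mapsto y+\ell(y)^je$ with $\ell$ linear and $\ell(e)=0$.

By Andersén's lemma [A; F, §4.10], every divergence-free homogeneous polynomial vector field is a finite sum of such fields $\ell(y)^je$. The first nonlinear term of a unimodular jet tangent to the identity is divergence-free. Induction on the order shows that every unimodular jet, at any source point, is the jet of an element of $\Gamma$. Apply this to $\iota\circ\xi^{-1}$. ∎

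## 4. Realizing loops in $X$

Consider a point of $\{\prod x_a=0\}$, and let $x_1,\dots,x_l$ be the coordinates vanishing there, after relabelling. Nondegeneracy gives local coordinates, uniform for $F$ near $F_0$, in which $X$ is
$$x_1\cdots x_l=t\qquad\text{or}\qquad x_1\cdots x_l=ty.\tag{4}$$
The second form occurs where $F_0=0$, and there $y$ is $F$ times a unit. Thus $X$ is smooth for small $t\neq0$. Write $t=e^{-T}$.

**Facets.** Suppose $z_i=0$, $\sum z_a=T$, and $\operatorname{Re}z_a$ is large for all $a\ne i$. Define $\theta_i(z)\in X$ by $x_i=1$ and $x_a=e^{-z_a+\rho}$, where $\rho$ is the small solution of $e^{(n+1)\rho}=F(x)$.

This is a local biholomorphism, periodic under $2\pi i(E_i\cap\mathbb Z^d)$. A point of $X$ with coordinates $x_i=1$, $x_a=e^{-z_a+o(1)}$ equals $\theta_i(z+o(1))$.

On $x_0=1$, the holomorphic volume form of $X$ is, up to a constant,
$$\Omega=\frac{d\log x_2\wedge\dots\wedge d\log x_{n+1}}{1-x_1\partial_1F/F}.$$
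So $\theta_0^*\Omega$ is a constant form times $1+o(1)$.

**Vertices.** At a decorated vertex $v$, put $x_a=e^{-Tv_a}\xi_a$ with $\xi_i=1$. As $(t,F)\to(0,F_0)$, the equation of $X$ tends locally uniformly to the suspension
$$\prod_a\xi_a=F_{0,J}(\xi).\tag{5}$$
In the time scale of the decoration, (5) contains the cylinders
$$\xi_a(\zeta,c)=e^{-c_a-\mu_a\zeta}\prod_{r\in R_a}(1+e^{\ell_r(c)+\zeta}).\tag{6}$$

The differential of the equation (5) does not vanish along (6). If at most one $\xi_b$ vanishes, differentiate in a suitable variable outside $J$. Otherwise use nondegeneracy.

By Cartan's Theorem B, there is a periodic holomorphic vector field along (6) on which this differential equals $1$. Moving along that field, the implicit function theorem deforms (6), on any compact set of $(e^\zeta,c)$, to a periodic holomorphic map $x(\zeta,c)$ into $X$. Formula (6) gives
$$x(\zeta,c)=\begin{cases}\theta_i(Tv+c+\zeta\mu+o(1)),&\operatorname{Re}\zeta=-\Lambda+O(1),\\ \theta_j(Tv+c-h(c)+\zeta\mu'+o(1)),&\operatorname{Re}\zeta=\Lambda+O(1).\end{cases}\tag{7}$$
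The errors are small when first $\Lambda$ is large and then $(t,F)$ is close to $(0,F_0)$. We now return to the time scale of the loop.

**Strings of charts.** A loop gives the following string of maps to $X$. We call them charts, although they need not be injective. Each has a *length* $L\in\mathbb C$.

- The initial chart is $g_0(\zeta,y)=\theta_0(Tp+y+\zeta\mu_0)$, $y\in E_{01}$. Its length is $Tl-\Lambda$, where $B=p+l\mu_0$.
- A vertex gives $x(\zeta-\Lambda,c)$, of length $2\Lambda$.
- The following segment, from $v$ to $v+l\mu'$, gives $\theta_j(Tv+y+(\zeta+\Lambda)\mu')$, $y\in E_{ij}$. Its length is $Tl-2\Lambda$, or $Tl-\Lambda$ for the last segment.

The last chart is followed by $g_0$.

Fix finitely many loops with integer ratios. Multiply all velocities by one positive integer so that all charts are $2\pi i$-periodic. Prescribe $\varepsilon>0$, $R>0$ and compact ranges for the variables $y$. By (7), suitable choices of $\Lambda$ and then of a neighbourhood of $(0,F_0)$ give the following.

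**(C1)** Each chart is defined for $-R<\operatorname{Re}\zeta<\operatorname{Re}L+R$, and $\operatorname{Re}L>1/\varepsilon$.

**(C2)** Consecutive charts satisfy $g(\zeta+L,y)=g'(\tau(\zeta,y))$ for $|\operatorname{Re}\zeta|<3$, where
$$\tau(\zeta,y)=(q'\zeta+\sigma(y),\varphi(y))+O(\varepsilon)$$
with a periodic holomorphic error. The holomorphic maps $\sigma,\varphi$ do not depend on $\Lambda,t,F$. The maps $\varphi$ are locally biholomorphic and compose to the holonomy. The factor $q'$ is the ratio at the last transition of a loop, and is $1$ elsewhere.

**(C3)** After scaling $\Omega$, we have $g_0^*\Omega=(1+O(\varepsilon))\,d\zeta\wedge dy$. The pullback of $\Omega$ to each last chart is uniformly bounded.

## 5. Sewing a half-infinite tube

Put $q=2^m$ and $K=6m$.

**Proposition 7.** *Fix $p$ and $y^\circ\in V$, and replace $\mu_0$ by a suitable positive integer multiple. For every small $\delta>0$, and all $(t,F)$ close enough to $(0,F_0)$ with $t\ne0$, there is a holomorphic map*
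$$H:\{\operatorname{Re}w>-\tfrac12\}\times\{|b|<2\delta\}\to X,$$
*$2\pi iq$-periodic in $w$, such that*
$$H(w,b)=g_0\big((w,y^\circ+b)+O(\delta^2)\big)\qquad(|\operatorname{Re}w|<\tfrac12).$$
*The error is holomorphic and periodic, and its constant is independent of $\delta,t,F$.*

*Proof.* All constants are independent of $\varepsilon$, $\delta$ and the position in the chain. The norm of a jet is the sum of the norms of its coefficients.

**Step 1: finitely many loops.** Let $\iota(b)=y^\circ+b$, and consider the compact set of $K$-jets
$$\mathcal N=\{\eta:\|\eta-\iota\|\le1,\ \|\det D\eta-1\|\le\varepsilon_0\}.$$
By Proposition 6 and compactness, we can choose $0<\varepsilon_0<1/2$ and finitely many loops with the following property. For each $\eta\in\mathcal N$ and $\lambda\in\{1,2\}$, one of these loops has ratio $\lambda^m$ and
$$\|\phi(\eta(\lambda b))-\iota\|<\tfrac12.\tag{8}$$

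Cover $\mathcal N$ by finitely many compact sets on each of which one choice works. The intermediate jets along the loops then range over compact sets and have invertible linear parts. Apply §4 on fixed neighbourhoods of the corresponding ranges, with $R$ large.

We shall concatenate infinitely many of these loops. The $N$-th loop will have ratio $q$ if $N\in\{q,q^2,\dots\}$, and ratio $1$ otherwise.

Number the charts $g_0,g_1,\dots$. Junction $j$ leads from $g_{j-1}$ to $g_j$ and has data $\tau_j,q_j,\sigma_j,\varphi_j$. Call it *contracting* if $q_j=q$. Put
$$M_j=q_1\cdots q_j,\qquad r_j=M_j^{-1/m}.$$
For any such concatenation, $cj\le M_j\le j$ for $j\ge1$, with a fixed $c>0$. Moreover, a contracting junction $j$ is immediately preceded by at least $cj$ noncontracting ones.

**Step 2: one junction.** Split the Banach space of bounded holomorphic $2\pi iq$-periodic maps $\{|\operatorname{Re}\zeta|<1\}\to\mathbb C^n$ by Fourier modes as $\mathcal H^+\oplus\mathbb C^n\oplus\mathcal H^-$. Elements of $\mathcal H^+$ extend to the left and elements of $\mathcal H^-$ to the right, with decay $e^{-|\operatorname{Re}\zeta|/q}$.

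In chart $j$ we seek a cylinder
$$Z_j(\zeta)=(\zeta,y_j)+u_j^-(\zeta-s_j)+u_{j+1}^+(\zeta-L_j),\qquad u_j^\pm\in\mathcal H^\pm .$$
At junction $j$ we impose
$$\begin{aligned}&\tau_j\big((\zeta,y_{j-1})+u_j^+(\zeta)+(P_ju_{j-1}^-)(\zeta+L_{j-1}-s_{j-1})\big)\\&\qquad=(q_j\zeta+s_j,y_j)+u_j^-(q_j\zeta)+u_{j+1}^+(q_j\zeta+s_j-L_j).\end{aligned}\tag{9}$$

At a noncontracting junction, $P_j$ is the identity, and (9) says that the cylinders match. At a contracting junction, $P_j$ averages over translations by $2\pi i$. There we solve (9) among $2\pi i$-periodic functions $u_j^+(\zeta)$ and $u_j^-(q\zeta)$.

Write $Y_j=(s_j,y_j,u_j^+,u_j^-)$. For bounded data, the terms containing $u_{j-1}^-$ and $u_{j+1}^+$ are $O(\varepsilon)$ by (C1). Without these terms and the error in (C2), equation (9) has the solution
$$\Phi_j^0(y_{j-1})=(\sigma_j(y_{j-1}),\varphi_j(y_{j-1}),0,0).$$
Its linearization in $Y_j$ is an isomorphism, because the derivative of the model transition is an invertible matrix independent of $\zeta$. The implicit function theorem gives a locally unique holomorphic solution
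$$Y_j=\Phi_j(Y_{j-1},u_{j+1}^+)=\Phi_j^0(y_{j-1})+O(\varepsilon).\tag{10}$$

From now on, the unknowns are $K$-jets in a parameter. Chart $j$ and $Y_j$ use the parameter $b_j$. We set $b_{j-1}=2b_j$ at contracting junctions and $b_{j-1}=b_j$ otherwise, and suppress these substitutions in the notation. By Cauchy estimates, (10) also holds for jets in the fixed bounded ranges of Step 1.

**Step 3: flux.** Write $(g_j\circ Z_j)^*\Omega=a_j(\zeta,b_j)\,d\zeta\wedge db_j$. The *flux* $I_j$ is the constant Fourier coefficient of $a_j$. It is a $(K-1)$-jet, and it can be computed on any circle $\operatorname{Re}\zeta=\text{const}$.

In an initial chart, computing on the middle circle and using (C3) gives
$$I_j=\det Dy_j+O(\varepsilon).\tag{11}$$

Suppose that $\det Dy_j=1+O(\varepsilon)$. We *normalize* by replacing $y_j$ with $y_j\circ\beta$, leaving the other data fixed, so that $I_j=1$. Here $\beta$ alters only the first coordinate $b^1$, and its first component $\beta^1$ vanishes on $b^1=0$.

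The equation for $\beta$ has the form $\partial\beta^1/\partial b^1+O(\varepsilon)=1$. Differentiation is an isomorphism between the jet spaces involved. Hence there is a unique solution near the identity. It depends holomorphically on the data, and
$$\|\beta-\mathrm{id}\|\le C\|I_j^{\rm old}-1\|.\tag{12}$$
We normalize in every initial chart, immediately after applying (10). Step 5 will show that this changes almost nothing.

**Step 4: choosing the path.** We use a graph transform. We construct holomorphic maps $\mathcal R_j$ on the unit ball of $\mathcal H^+$-valued jets. The value $\mathcal R_j(u)$ is $Y_j$ in a solution of the first $j$ equations, with normalizations, when $u_{j+1}^+=u$.

Let $\eta_j$ be the $y$-component of $\mathcal R_j(0)$. Start with $\mathcal R_0(u)$ equal to the normalization of $(0,\iota,0,0)$. We maintain two assertions.

- **(a)** For $j\ge1$, $\mathcal R_j(u)=\Phi_j^0(\eta_{j-1})+O(\varepsilon)$ on the unit ball.
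- **(b)** In each initial chart, $\eta_j\in\mathcal N$ and $\det D\eta_j=1+O(\varepsilon)$.

In each initial chart, choose the next loop by (8), with the scheduled ratio.

Given $\mathcal R_{j-1}$ and $u$, consider the map sending $u'$ to the $u^+$-component of $\Phi_j(\mathcal R_{j-1}(u'),u)$. By (10), it maps the unit ball holomorphically into a ball of radius $C_1\varepsilon$, where $C_1$ depends only on Step 1. It therefore has a unique fixed point $u'$, which is holomorphic in $u$. Define
$$\mathcal R_j(u)=\Phi_j(\mathcal R_{j-1}(u'),u),$$
followed by normalization if chart $j$ is initial.

The oscillation of $\mathcal R_{j-1}$ is less than $1$. The Schwarz lemma gives
$$\|\mathcal R_{j-1}(u')-\mathcal R_{j-1}(0)\|\le C_1\varepsilon.$$
This proves (a) before normalization, with a constant independent of the preceding steps.

The loops have bounded length. At the end of a loop starting from $\eta$, we thus have $y_j=\phi(\eta(\lambda b))+O(\varepsilon)$. By (3) and (b), its Jacobian is $1+O(\varepsilon)$. Normalization is therefore possible and changes it by $O(\varepsilon)$. Now (8) and (11) give (b), with the fixed constant of (11). The induction closes for small $\varepsilon$.

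This determines the infinite path. The maps $u\mapsto\mathcal R_j(u)^+$ are uniform contractions of the ball of radius $1/2$. Their backward compositions converge to a sequence with $u_j^+=\mathcal R_j(u_{j+1}^+)^+$. Then $Y_j=\mathcal R_j(u_{j+1}^+)$ solves the infinite system. All these jets are bounded, $u_j^\pm=O(\varepsilon)$, and the matrices $Dy_j(0)^{-1}$ are bounded.

**Step 5: averaging and normalization are negligible.** Let $\#$ denote translation by $2\pi i$, and put
$$D_i^\pm=\|u_i^\pm-(u_i^\pm)^\#\|.$$
At a noncontracting junction, $\Phi_i$ commutes with $\#$, by uniqueness. Cauchy estimates in (10) give
$$D_i^++D_i^-\le C\varepsilon(D_{i-1}^-+D_{i+1}^+).$$

Let $j$ be contracting, so that $D_j^+=0$. Along the preceding noncontracting run, the numbers $D_i^*=\max_{i\le l<j}(D_l^++D_l^-)$ satisfy $D_i^*\le2C\varepsilon D_{i-1}^*$. The run has length at least $cj$. For small $\varepsilon$ it follows that
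$$\|u_{j-1}^--P_ju_{j-1}^-\|\le C\varepsilon e^{-j}.\tag{13}$$

At a noncontracting junction, (9) preserves flux, since a shift $\zeta\mapsto\zeta+s_j(b)$ preserves constant Fourier coefficients. At a contracting junction, the factor $q$ from $\zeta$ cancels the factor $2^m$ from the parameter. Only the averaging can change the flux there, and by (C3) and (13) the change is $O(\varepsilon e^{-j})$.

The flux is exactly $1$ at the start of every loop. By (12), normalization is therefore trivial at the end of a loop of ratio $1$. At a contracting junction it is $O(\varepsilon e^{-j})$.

Thus the true matching equations, namely (9) with $P_j$ omitted, hold as $K$-jets up to $O(\varepsilon e^{-j})$.

**Step 6: from jets to maps.** Regard the jets as polynomials. The matching error at junction $j$ is then
$$O(|b_j|^{K+1}+\varepsilon e^{-j}).$$
Introduce global coordinates $(w,b)$ by
$$b_j=r_jb,\qquad c_0=0,\qquad c_{j+1}(b)-c_j(b)=\frac{L_j-s_j(r_jb)}{M_j},$$
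$$H_j(w,b)=(g_j\circ Z_j)\big(M_j(w-c_j(b))+s_j(r_jb),\ r_jb\big).$$
Junction $j$ lies at $\operatorname{Re}(w-c_j(b))=0$. The derivatives of the $c_j$ are uniformly bounded, because $\sum r_j/M_j<\infty$. For small $\varepsilon$,
$$\operatorname{Re}(c_{j+1}-c_j)\ge2q/j\qquad(j\ge1).\tag{14}$$
In particular $\operatorname{Re}c_j\to\infty$.

Near the junction, $Z_j$ has uniformly bounded local inverses in $(\zeta,b_j)$. Take $\varepsilon\le\delta^2$ and put $a=1/(4q)$. On $\{|\operatorname{Re}(w-c_j)|<2a/j,\ |b|<3\delta\}$ we obtain
$$H_{j-1}=H_j\circ(\mathrm{id}+\gamma_j),$$
where $\gamma_j$ is holomorphic and $2\pi iq$-periodic. Since $K=6m$,
$$|\gamma_j|\le Cr_j^{-1}\big((r_j\delta)^{K+1}+\varepsilon e^{-j}\big)\le C\delta^2j^{-6}.\tag{15}$$

For $j\ge1$ set
$$W_j=\{\operatorname{Re}c_j-a/j<\operatorname{Re}w<\operatorname{Re}c_{j+1}+a/(j+1),\ |b|<2\delta\}.$$
Define $W_0$ in the same way, with left boundary $\operatorname{Re}w=-1/2$.

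Consider periodic holomorphic maps $f_j:W_{j-1}\cap W_j\to\mathbb C^n$ with $\|f\|=\sup_j j^6\|f_j\|_\infty<\infty$. Split $f_j=f_j^-+f_j^{\ge0}$ into negative and nonnegative modes in $w$. Cauchy's formula bounds both parts by $Cj^{-5}\|f\|$ on their half-planes. The negative part also decays like $e^{-\operatorname{Re}(w-c_j)/q}$. On $W_j$ put
$$\omega_j=\sum_{1\le i\le j}f_i^--\sum_{i>j}f_i^{\ge0}.$$
Then $\omega_j-\omega_{j-1}=f_j$, and (14) gives
$$|\omega_j|\le C\|f\|\Big(\sum_{1\le i\le j}i^{-5}(i/j)^2+\sum_{i>j}i^{-5}\Big)\le\frac{C\|f\|}{(j+1)^2}.\tag{16}$$

We solve
$$f_j=\gamma_j\circ(\mathrm{id}+\omega_{j-1})$$
on the ball $\|f\|\le C\delta^2$, with $C$ from (15). By (16), the arguments stay at distance at least a constant times $\delta/j$ from the boundary of the domain of $\gamma_j$. There $|D\gamma_j|\le C\delta j^{-5}$. So the right side preserves the ball and has Lipschitz constant $O(\delta)$. It has a fixed point for small $\delta$.

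The maps $H_j\circ(\mathrm{id}+\omega_j)$ now agree on overlaps and define $H$. Finally, $Z_0=(w,y^\circ+b)+O(\varepsilon)$ and $\omega_0=O(\delta^2)$, which gives the stated estimate. ∎

## 6. Proof of Theorem 1

Throughout, $(t,F)$ is sufficiently close to $(0,F_0)$. We impose only finitely many such conditions.

**Step 1: tori contained in $G$.** Let $p$ be a rational interior point of $\Delta_i$. We claim that, for some $c>0$ independent of $(t,F)$,
$$\theta_i(Tp+z)\in G\qquad(z\in E_i,\ |\operatorname{Re}z|<c).\tag{17}$$

By symmetry take $i=0$, and fix an imaginary $z^\circ\in E_0$. Apply Proposition 7, and apply it again with the indices $1,2$ interchanged. Make affine changes of parameters and adjust $\delta$ by a constant factor. We obtain two half-tubes in opposite directions with a common period. On a fixed strip around $\operatorname{Re}w=0$, both have the form
$$\theta_0\big(Tp+z^\circ+w(e_1-e_2)+b+O(\delta^2)\big),\qquad|b|<2\delta .$$

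Their transition is $\mathrm{id}+O(\delta^2)$. The contraction of Step 6 above, with a single junction, glues them to a holomorphic map
$$H:\mathbb C\times\{|b|<\delta\}\to X$$
of the same form near $w=0$.

For small $\delta$, the map $H$ has a local inverse on the image under $\theta_0$ of a ball about $Tp+z^\circ$, of radius comparable to $\delta$. There $H(H^{-1}(y)+(\tau,0))$ is entire in $\tau$. Its initial velocity, in the coordinate $z$, is $e_1-e_2+O(\delta)$.

Permuting indices gives the velocities $e_1-e_a+O(\delta)$ for $2\le a\le n+1$, and these form a basis. Fix such a $\delta$. Periodicity and compactness of the torus of imaginary $z^\circ$ now prove (17).

**Step 2: points away from $F=0$.** Fix an index $a$. On $\mathbb R^{n+1}/\mathbb R(1,\dots,1)$, with coordinates indexed by $b\ne a$, consider the convex function
$$\nu(v)=\sum_{b\ne a}(v_b-\min v).$$
Deleting $p_a$ from rational interior points $p$ of the facets $\Delta_i$, $i\ne a$, gives a dense subset of $\{\nu<1\}$. Choose finitely many such points whose convex hull contains $\{\nu\le1-1/d\}$. They lie in $\{\nu<1-\eta\}$ for some $\eta>0$.

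For $x'=(x_b)_{b\ne a}$ in the torus of $\mathbb P^n$, put $\operatorname{Log}x'=(\log|x_b|/\log|t|)_b$. Suppose $\nu(\operatorname{Log}x')<1-\eta$, and normalize $\max|x_b|=1$. By Rouché's theorem, the equation
$$x_a=tF(x)\Big/\prod_{b\ne a}x_b$$
has exactly one solution with $|x_a|<2$, and this solution is $O(|t|^\eta)$. It defines a holomorphic map $x'\mapsto\Theta(x')\in X$.

Let $\mathcal G$ be the open set of $v\in\{\nu<1-\eta\}$ for which $\Theta(\operatorname{Log}^{-1}v)\subset G$. It contains the chosen points, by (17).

If two points of $\mathcal G$ are joined by a segment of rational direction, then Lemma 3, applied to monomial annuli, puts the segment in $\mathcal G$. Since $\mathcal G$ is open and rational directions are dense, $\mathcal G$ is convex. Hence it contains $\{\nu\le1-1/d\}$. We do this for each $a$.

Now fix $\rho_0>0$. Let $x\in X$ satisfy $\max|x_b|=1$ and $|F(x)|\ge\rho_0$, and let $x_a$ be a coordinate of least modulus. Then $|x_a|^{n+1}\le|tF(x)|$, so for small $t$
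$$\prod_{b\ne a}|x_b|\ge|\rho_0t|^{1-1/(n+1)}\ge|t|^{1-1/d}.$$
Therefore
$$X\cap\{|F|\ge\rho_0\}\subset G.\tag{18}$$

**Step 3: the remaining points.** Cover $\{\prod x_a=F_0=0\}$ by finitely many polydiscs of a small radius $\rho$, whose doubles are coordinate charts of the second type in (4). Take a point of $X$ in one of them, so that
$$x_1\cdots x_l=ty,\qquad|x_i|<\rho,\qquad|y|<\rho .$$
For small $t$, choose radii with $|x_i|<R_i<\rho$ and $\prod R_i=\rho|t|$.

Let $x_i(\tau)$ be a Möbius map of the unit disc onto the disc of radius $R_i$, with $x_i(0)=x_i$. Put $y(\tau)=\prod x_i(\tau)/t$, and keep the other coordinates fixed. This is a disc in $X$ through the given point, and $|y|=\rho$ on its boundary.

By (18), with $\rho_0$ chosen in terms of the finite cover, the boundary lies in $G$. Lemma 3 puts the given point in $G$. Outside these polydiscs, $|F|$ is uniformly bounded below on $X$, so (18) applies directly.

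Thus $G=X$, and $X$ is Oka by Theorem A. ∎
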